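\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\p{\mathfrak p}
\def\fP{\mathfrak P}
\def\Fil{\mathrm{Fil}}
\def\gr{\mathrm{gr}}
\def\Qpbar{\overline{\Q}_p}

\begin{document}
\title{Local indecomposability in weight three at infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic Galois representations of a non-CM newform are expected, after Greenberg and Coleman, to be indecomposable at $p$. In weight greater than two this was not known to hold at infinitely many ordinary primes for any single form. We give the first such forms. For every $\varepsilon>0$ we obtain a non-CM Hilbert newform of parallel weight $3$ that is indecomposable at every place above $p$, for a set of primes $p$ of lower density at least $1-\varepsilon$. We also obtain one that is ordinary and non-split at some place above $p$, for a set of the same size. The forms come from the hypergeometric surfaces behind Ap\'ery's approximations to $\zeta(2)$. The proof turns a local splitting into a zero of a solution of Ap\'ery's recurrence modulo $p$, and bounds the number of such zeros with an auxiliary polynomial.
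\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{GV}, Ghate and Vatsal studied the following question of Greenberg. If a newform of weight at least $2$ is ordinary at $p$, and its $p$-adic Galois representation splits on a decomposition group at $p$, must the form have complex multiplication (CM)? Coleman \cite{Col} was led to the same problem by overconvergent modular forms, and it was extended to Hilbert modular forms in \cite{BGV}.

In weight $2$ one can use abelian varieties, and a positive answer is known in great generality by work of Hida \cite{Hida} and Zhao \cite{Zhao}. In higher weight, the available results fix the prime. Under suitable hypotheses, they treat all but finitely many members of a Hida family \cite{GV,BGV}, or forms congruent to a CM form modulo $p$ \cite{CWE}. An individual prime can also be tested with the criterion of Gross \cite{Gross}. To our knowledge, the following weak form of the problem has remained open.
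\begin{quote}
\emph{Is there a non-CM elliptic or Hilbert newform of weight greater than $2$ that is locally indecomposable at infinitely many ordinary primes?}
\end{quote}
Even the existence of infinitely many ordinary primes is difficult in higher weight. For Ramanujan's $\Delta$ it was proved only very recently \cite{Delta}.

The goal of this paper is to answer the displayed question. For a Hilbert newform $f$ of parallel weight $3$ and an embedding $\lambda$ of its Hecke field in $\Qpbar$, let $\rho_{f,\lambda}$ be the associated representation, normalized to have the Hodge--Tate weights $\{0,2\}$ of an $H^2$. Let $\p\mid p$ be a prime with decomposition group $G_\p$. We call a two-dimensional representation with these weights \emph{ordinary at $\p$} if its restriction to $G_\p$ contains an unramified character. We call it \emph{strongly indecomposable at $\p$} if it is not a sum of two characters on any open subgroup of $G_\p$.

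\begin{theorem}\label{thm:all}
For every $\varepsilon>0$, there are a non-CM Hilbert newform $f$ of parallel weight $3$ and a set $\mathcal P$ of rational primes of lower density at least $1-\varepsilon$ with the following property. For every $p\in\mathcal P$ and every $p$-adic embedding $\lambda$, the representation $\rho_{f,\lambda}$ is strongly indecomposable at every prime $\p\mid p$.
\end{theorem}

\begin{theorem}\label{thm:ord}
For every $\varepsilon>0$, there are a non-CM Hilbert newform $f$ of parallel weight $3$ and a set $\mathcal P$ of rational primes of lower density at least $1-\varepsilon$ with the following property. For every $p\in\mathcal P$ and every $p$-adic embedding $\lambda$, there is a prime $\p\mid p$ at which $\rho_{f,\lambda}$ is both ordinary and strongly indecomposable.
\end{theorem}

Both theorems come from the surfaces
\begin{equation}\label{eq:ZN}
Z_N:\qquad u^N=\frac{x(1-x)y(1-y)}{1-xy},\qquad u\neq0 .
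\end{equation}
Their periods are ${}_3F_2(1)$ series. For odd $N\ge3$, the second cohomology of $Z_N$ gives a compatible system of two-dimensional representations $\rho_{N,\lambda}$ of the absolute Galois group of $F_N=\Q(\zeta_N+\zeta_N^{-1})$. Here $\lambda$ runs over the $p$-adic embeddings of $\Q(\zeta_{4N})$.

\begin{theorem}\label{thm:N}
For every sufficiently large odd $N$, there is a set $\mathcal P_N$ of rational primes of lower density at least $1-N^{-1/11}$ such that the following holds for all $p\in\mathcal P_N$ and all $p$-adic $\lambda$. Among the primes of $F_N$ above $p$,
\begin{enumerate}
\item a proportion at least $1-N^{-1/11}$ are primes at which $\rho_{N,\lambda}$ is strongly indecomposable;
\item a proportion at least $1-o_N(p)N^{-1/11}$ are primes at which $\rho_{N,\lambda}$ is ordinary and strongly indecomposable, where $o_N(p)$ is the order of $p$ modulo $N$.
\end{enumerate}
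\end{theorem}

\begin{remark}
These results do not settle Greenberg's question in full, since it concerns every form and every ordinary prime. Our forms live over totally real fields of large degree, and we obtain no elliptic newform. Our densities count rational primes $p$, and the primes $\p$ above them need not have degree one.
\end{remark}

The surfaces $Z_N$ are birational to the elliptic modular surfaces of certain cyclic covers of the modular curve $X_1(5)$. They were studied for small $N$ by Li--Long--Yang \cite{LLY} and Atkin--Li--Long \cite{ALL}, and potential automorphy for the family was studied by Li--Liu--Long \cite{LLL}. Our $p$-adic argument rests on the decomposition of Deligne--Illusie \cite{DI}, in the form used for cyclic covers by Esnault--Viehweg \cite{EV}. Our use of Siegel's lemma at many primes at once is in the tradition of Perelli--Zannier \cite{PZ}. Other nonvanishing statements modulo infinitely many primes have recently been proved with determinants \cite{Bach,Delta}. We do not use those results.

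The geometry of $Z_N$ is described in \S\ref{sec:geom}, which ends with an outline of the proofs. We construct $\rho_{N,\lambda}$ in \S\ref{sec:reps} and compute its crystalline Frobenius modulo $p$ in \S\ref{sec:frob}. The Diophantine estimate is proved in \S\ref{sec:zeros}, and the main theorems in \S\ref{sec:proofs}. Some open problems are listed in \S\ref{sec:future}, and the notation is collected in Appendix~\ref{sec:notation}.

\section{Ap\'ery's recurrence and the surfaces \texorpdfstring{$Z_N$}{ZN}}\label{sec:geom}

\subsection{Geometric background}
Let $S$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ over $\Z$ at $(1,1)$, $(0,\infty)$ and $(\infty,0)$. This is the moduli space $\overline M_{0,5}$. Its boundary $D$ is a relative normal crossing divisor with ten components. They are the three exceptional curves and the strict transforms of $x=0,1,\infty$, of $y=0,1,\infty$, and of $xy=1$. Put $U=S\setminus D$ and
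\[
t=\frac{x(1-x)y(1-y)}{1-xy},\qquad \omega=\frac{dx\wedge dy}{1-xy}.
\]
Let $D_0$ be the pentagon formed by $x=0,1$, by $y=0,1$, and by the curve above $(1,1)$. Let $D_\infty=D-D_0$ be the complementary pentagon. A direct computation gives
\begin{equation}\label{eq:div}
\operatorname{div}(t)=D_0-D_\infty,\qquad \operatorname{div}(\omega)=-D_\infty .
\end{equation}
The symmetric group on five letters acts on $S$, and contains an element $\iota$ of order $4$ that exchanges the two pentagons. By \eqref{eq:div},
\begin{equation}\label{eq:iota}
\iota^*t=\pm t^{-1},\qquad \iota^*\omega=\pm t^{-1}\omega .
\end{equation}
The signs will not matter.

For a scalar $s$ and a divisor $B$ supported on $D$, let $\cL(s,B)=t^s\cO_S(B)$. This is a line bundle with the logarithmic connection $t^sh\mapsto t^s(dh+sh\,dt/t)$. Let $H(s)$ be the second de Rham cohomology of its restriction to $U$. It depends only on $s$ modulo $\Z$, and it contains the classes
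\[
e_{s+j}=[t^{s+j}\omega],\qquad j\in\Z .
\]
Suppose that $s\in\C\setminus\Z$. The monodromy around each component of $D$ is then nontrivial, so cohomology agrees with compactly supported cohomology. Since $U$ is affine with Euler characteristic $2$, the cohomology is concentrated in degree $2$ and $\dim H(s)=2$.

The surface $Z_N$ is the \'etale cover $u^N=t$ of $U$. For $0<a<N$, set
\[
s_a=-a/N,\qquad t^{s_a}=u^{-a}.
\]
On the normalization of $S$ in $Z_N$, the eigensheaf of the structure sheaf belonging to $u^{-a}$ is $\cL(s_a,-D_0)$. By \cite[\S3]{EV}, the corresponding eigenspace of $H^2_{\rm dR}(Z_N)$ is
\begin{equation}\label{eq:eigen}
H(s_a)=\mathbb H^2\bigl(S_\Q,\Omega^\bullet(\log D)\otimes\cL(s_a,-D_0)\bigr).
\end{equation}
The spectral sequence of this complex degenerates at $E_1$ and gives the Hodge filtration.

\begin{lemma}\label{lem:hodge}
The space $H^j(S_\Q,\Omega^i(\log D)(-D_0))$ has dimension $1$ for $(i,j)=(2,0)$ and $(0,2)$, and vanishes otherwise. The same holds over $\F_p$ for all large $p$. In particular, $\Fil^1H(s_a)=\Fil^2H(s_a)$ is the line spanned by $e_{s_a}$.
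\end{lemma}

\begin{proof}
By \eqref{eq:div}, the bundle $\Omega^2(\log D)(-D_0)$ is trivial with generator $\omega$, and $\cO(-D_0)$ is the canonical bundle. This gives the two nonzero groups. They exhaust the cohomology, by degeneration for any one $N\geq2$. The assertion for large $p$ follows by spreading out.
\end{proof}

\subsection{The recurrence}
Put $P(s)=11s^2+11s+3$ and consider the equation
\begin{equation}\label{eq:rec}
(s+1)^2\,Y(s+1)+P(s)\,Y(s)-s^2\,Y(s-1)=0 .
\end{equation}
For $s>-1$, let $I(s)=\iint_{[0,1]^2}t^s\omega>0$. By Ap\'ery \cite{Ap} and Beukers \cite{Be}, the bounded sequence $I(n)$ satisfies \eqref{eq:rec} for integers $n\geq1$, and
\[
I(n)=(-1)^n\bigl(b_n\zeta(2)-a_n\bigr),\qquad b_n=\sum_k\binom nk^2\binom{n+k}{k}.
\]
Here $a_n\in\Q$ and $a_{n+1}b_n-a_nb_{n+1}\neq0$. Consequently,
\begin{equation}\label{eq:transc}
I(n+1)/I(n)\ \text{ is transcendental for every } n\geq0 .
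\end{equation}

\begin{lemma}\label{lem:rec}
For every $s\in\C\setminus\Z$, the classes $e_{s-1},e_s,e_{s+1}$ satisfy \eqref{eq:rec}. Moreover, $e_{-1/2}$ and $e_{1/2}$ form a basis of $H(-1/2)$.
\end{lemma}

\begin{proof}
For transcendental $s$, the three classes are linearly dependent over $\Q(s)$. After clearing denominators, some nontrivial $\Q[s]$-linear combination of the three forms is the derivative of $t^s\eta$, where $\eta$ is a $1$-form on $U$ depending polynomially on $s$. Take $s$ to be a large integer and integrate over the square. By Stokes' theorem, the same relation holds for $I(n)$. By \eqref{eq:transc}, it is proportional to \eqref{eq:rec}. Thus the classes satisfy \eqref{eq:rec} for all but finitely many $s$. They do so for all $s\notin\Z$, since the $H(s)$ form a holomorphic vector bundle on $\C\setminus\Z$.

We have $e_{-1/2}\neq0$ by Lemma~\ref{lem:hodge}. Suppose that $e_{1/2}=c\,e_{-1/2}$. Integration over the square gives $c=I(1/2)/I(-1/2)>0$. Applying $\iota$ and using \eqref{eq:iota}, we get $e_{-3/2}=\pm c\,e_{-1/2}$. At $s=-1/2$, the recurrence reads $e_{1/2}+e_{-1/2}-e_{-3/2}=0$. Hence $c+1\mp c=0$, which is impossible.
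\end{proof}

\subsection{Outline of the proofs}
A \emph{solution modulo $p$} will mean a nonzero function
\[
Y:\{0,1,\dots,p-1\}\longrightarrow\F_p
\]
that satisfies \eqref{eq:rec} for $s=1,\dots,p-2$. The outer coefficients are units in this range, so $Y$ never vanishes at two consecutive points. For $p\nmid N$, let $r_p(a)\in\{0,\dots,p-1\}$ be the residue of $s_a$ modulo $p$. We identify $(\Z/N\Z)^\times$ with the integers $0<a<N$ coprime to $N$.

In \S\ref{sec:frob} we attach two solutions modulo $p$ to each large prime $p$. If $\rho_{N,\lambda}$ is non-ordinary or decomposable at a place above $p$, then one of the two vanishes at some $r_p(a)$. What matters is that the two solutions do not depend on $a$. In \S\ref{sec:zeros} we show that, however one chooses a solution modulo each prime, it vanishes at few of the points $r_p(a)$ on average over $p$. To see this, we build one polynomial that vanishes modulo $p$ along the chosen solution for all $p$ in a dyadic range. Too many zeros would give it integer values divisible by too many primes for their size. These values would vanish, contradicting a bound for the degree of a resultant.

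\section{Constructing the representations \texorpdfstring{$\rho_{N,\lambda}$}{rho}}\label{sec:reps}

Let $N\geq3$ be odd, and put $K=\Q(\zeta_N)$, $F=F_N$ and $E=\Q(\zeta_{4N})$. Fix a faithful character $\chi:\mu_N(K)\to E^\times$. For $\lambda:E\hookrightarrow\Qpbar$, let $W_\chi$ be the $\lambda\circ\chi$-eigenspace of $H^2_{\text{\'et}}(Z_{N,\overline\Q},\Qpbar)$. It has dimension $2$ and is stable under $G_K$. The elements of $G_F\setminus G_K$ exchange $W_\chi$ and $W_{\chi^{-1}}$.

Since $N$ is odd, \eqref{eq:iota} lets us lift $\iota$ to $Z_N$ over $\Q$ by $u\mapsto\pm u^{-1}$. The lift has order $4$, and it also exchanges $W_\chi$ and $W_{\chi^{-1}}$. Let $J$ be the operator that equals $\iota$ where $\iota^2=1$, and $\sqrt{-1}\,\iota$ where $\iota^2=-1$. Then $J^2=1$, and $J$ commutes with the Galois action. We can therefore define a representation of $G_F$ on $W_\chi$ by
\[
\rho_{N,\lambda}(\gamma)=\gamma\quad(\gamma\in G_K),\qquad
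\rho_{N,\lambda}(\gamma)=J\gamma\quad(\gamma\notin G_K).
\]

We use the rank two case of the following potential automorphy theorem.

\begin{theorem}[{\cite[Theorem 5.4.1]{BLGGT}}]\label{thm:blggt}
An irreducible, regular, totally odd, essentially self-dual weakly compatible system of Galois representations of a totally real field becomes cuspidal automorphic over a finite totally real extension.
\end{theorem}

\begin{proposition}\label{prop:aut}
There are a finite totally real extension $F'/F$ and a Hilbert newform $f_N$ over $F'$ of parallel weight $3$ such that $\rho_{f_N,\lambda}\cong\rho_{N,\lambda}|_{G_{F'}}$ for every $\lambda$.
\end{proposition}

\begin{proof}
The $\chi$-part of the cohomology of $Z_N$ lies in degree $2$ and agrees with its compactly supported version. It is therefore pure of weight $2$. By the Lefschetz trace formula, the Frobenius traces of $\rho_{N,\lambda}$ lie in $E$ and are independent of $\lambda$. The representations are de Rham, and crystalline at good primes. By Lemma~\ref{lem:hodge}, their Hodge--Tate weights are $\{0,2\}$ at every embedding. So they form a regular weakly compatible system, which is essentially self-dual because its rank is $2$.

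In Betti cohomology, complex conjugation exchanges the Hodge types $(2,0)$ and $(0,2)$, while $J$ preserves them. Hence the system is totally odd. A de Rham character of a totally real field is a finite order twist of a power of the cyclotomic character. If $\rho_{N,\lambda}$ were reducible, its constituents would thus have weights $0$ and $4$, contradicting purity. Theorem~\ref{thm:blggt} now applies.
\end{proof}

\section{The divided Frobenius}\label{sec:frob}

\subsection{Background}
Fix $N$, and let $p>\max(N,3)$ be large enough that Lemma~\ref{lem:hodge} applies and that an equivariant normal crossing compactification of $Z_N$ has good reduction. By the comparison theorem for open varieties \cite{Fal,Yam}, the representation $H^2_{\text{\'et}}(Z_{N,\Qpbar},\Q_p)$ is crystalline. Its filtered Frobenius module is $H^2_{\rm dR}(Z_N/\Q_p)$, with the Hodge filtration and the logarithmic crystalline Frobenius $\Phi$. The comparison is compatible with automorphisms.

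By Lemma~\ref{lem:hodge},
\[
\Lambda_a=\mathbb H^2\bigl(S_{\Z_p},\Omega^\bullet(\log D)\otimes\cL(s_a,-D_0)\bigr)
\]
is free of rank $2$, and the cohomology vanishes in all other degrees. Fix a generator of $H^2(S_{\Z_p},\cO(-D_0))$ and lift it to $h_a\in\Lambda_a$. Then $e_{s_a},h_a$ is a basis of $\Lambda_a$.

We recall how $\Phi$ is computed; see \cite[\S2]{HK} and \cite[Chapter I]{Kato}. Cover the $p$-adic completion of $S$ by affines $S_i$ with logarithmic Frobenius lifts. For a finite set $I$ of indices, let $\mathcal D_I$ be the $p$-adically completed logarithmic divided power envelope of $\bigcap_{i\in I}S_i$ in $\prod_{i\in I}S_i$. It is $p$-torsion free. It carries a Frobenius lift $\sigma$, and the ideal $\mathcal J$ of the intersection has divided powers. Let $t_i$ be the pullback of $t$ from $S_i$. Then $t_j/t_i\in1+\mathcal J$, and for $s\in\Z_p$ we have the $p$-adically convergent series
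\begin{equation}\label{eq:power}
(t_j/t_i)^s=\sum_{n\geq0}s(s-1)\cdots(s-n+1)\,(t_j/t_i-1)^{[n]}.
\end{equation}

Let $C(s,B)$ be the total \v Cech complex of the logarithmic de Rham complexes of $\cL(s,B)$ on the $\mathcal D_I$. On $\mathcal D_I$ we write its elements as $t_i^s\eta$, where $i=\min I$ and $\eta$ is a form with values in the pullback of $\cO(B)$. The complex is filtered by $\Fil^k=\sum_n\mathcal J^{[k-n]}\Omega^n$. By the Poincar\'e lemma, it computes the hypercohomology of $\Omega^\bullet(\log D)\otimes\cL(s,B)$ with its Hodge filtration. Frobenius is the map of complexes
\begin{equation}\label{eq:Phi}
\Phi:C(s,B)\longrightarrow C(ps,pB),\qquad
t_i^s\eta\longmapsto t_i^{ps}\bigl(\sigma(t_i)/t_i^p\bigr)^s\sigma(\eta).
\end{equation}
It sends $\Fil^k$ into $p^kC(ps,pB)$ for $k<p$.

Suppose that $a\equiv pa'\pmod N$, with $0<a,a'<N$. Then
\begin{equation}\label{eq:r}
s_a=ps_{a'}+r_p(a),\qquad r_p(a)=\frac{pa'-a}{N}.
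\end{equation}
It follows that $\cL(ps_{a'},-pD_0)\subset\cL(s_a,-D_0)$. Composing \eqref{eq:Phi} with this inclusion gives a map $\Phi:\Lambda_{a'}\to\Lambda_a$. This is the Frobenius of $Z_N$, since $\sigma$ extends to the cover by $\sigma(u)=u^p(\sigma(t)/t^p)^{1/N}$.

\subsection{Independence of the exponent}
Put $B_p=-D_0+(p-1)D_\infty$ and
\[
V_p=\mathbb H^2\bigl(S_{\F_p},\Omega^\bullet(\log D)(B_p)\bigr).
\]
For $0\leq n\leq p-1$, the form $t^n\omega$ is a section of $\Omega^2(\log D)(B_p)$. Let $\bar e_n\in V_p$ be its class.

\begin{lemma}\label{lem:flat}
For every large $p$ there is a basis $\gamma_0,\gamma_2$ of $V_p$, independent of $a$, with the following properties.
\begin{enumerate}
\item For each $0<a<N$, there is an isomorphism $\Lambda_a/p\cong V_p$ under which
\[
e_{s_a}\mapsto\bar e_{r_p(a)},\qquad
\Phi(h_{a'})\mapsto\gamma_0,\qquad
p^{-2}\Phi(e_{s_{a'}})\mapsto\gamma_2 .
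\]
\item The functions $Y_{p,0}(n)=\det(\gamma_0,\bar e_n)$ and $Y_{p,2}(n)=\det(\gamma_2,\bar e_n)$ are solutions modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s'=s_{a'}$ and $r=r_p(a)$. By \eqref{eq:r},
\[
\cL(s_a,-D_0)=\cL\bigl(ps',-(r+1)D_0+rD_\infty\bigr)\subset\cL(ps',B_p).
\]
We pass from the larger bundle to the smaller by removing one component of $D$ at a time. The residues that occur are $ps'+n$ for $1\leq n\leq r$, and $-ps'-n$ for $r<n\leq p-1$. All of them are units. The quotient complex at each step is therefore acyclic, as in \cite[\S2]{EV}. Hence $\Lambda_a\cong H^2(C(ps',B_p))$.

The differential of $C(s,B)$ involves $s$ only through $s\,dt_i/t_i$ and the factors \eqref{eq:power}. We draw two conclusions. First, $C(s,B)/p$ depends only on $s$ modulo $p$. Thus $C(ps',B_p)/p=C(0,B_p)/p$, and we obtain an isomorphism $\Lambda_a/p\cong V_p$ with
\begin{equation}\label{eq:red}
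e_{ps'+n}\longmapsto\bar e_n\qquad(0\leq n\leq p-1).
\end{equation}
Second, the graded complexes $\gr^kC(s,B)$ do not depend on $s$ at all. Indeed, multiplication by $dt_i/t_i$ or by $(t_j/t_i)^s-1$ raises the filtration.

For $k=0,2$, the map $p^{-k}\Phi$ modulo $p$ kills $\Fil^{k+1}$. It therefore induces
\[
\gr^kC(s',-D_0)/p\longrightarrow C(ps',-pD_0)/p\longrightarrow C(0,B_p)/p .
\]
The factor $(\sigma(t_i)/t_i^p)^{s'}$ in \eqref{eq:Phi} is congruent to $1$ modulo $p$. So neither the source, nor the target, nor the map depends on $s'$. Let $\gamma_0$ be the image of our generator of $H^2(\cO(-D_0))$, and let $\gamma_2$ be the image of $\omega$. The formulas in (1) follow.

By these formulas, the determinant of $\Phi:\Lambda_{a'}\to\Lambda_a$ has valuation at least $2$, with equality exactly when $\gamma_0,\gamma_2$ are independent. Weak admissibility of $\bigoplus_a\Lambda_a\otimes\Q_p$ says that the average of these valuations is $2$. Hence $\gamma_0,\gamma_2$ is a basis.

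By Lemma~\ref{lem:rec} and \eqref{eq:red}, the vectors $\bar e_n$ satisfy \eqref{eq:rec} for $1\leq n\leq p-2$. To prove (2), it remains to see that they span $V_p$. This assertion does not involve $N$, so we may take $N=2$. By Lemma~\ref{lem:rec}, the classes $e_{-1/2},e_{1/2}$ form a basis of the corresponding lattice for all large $p$. They reduce to $\bar e_{(p-1)/2}$ and $\bar e_{(p+1)/2}$.
\end{proof}

\subsection{A criterion for indecomposability}
Let $N$ be odd again, and fix $\lambda$. Let $\fP\mid p$ be a prime of $K$, and let $L/K_\fP$ be a finite extension with maximal unramified subfield $L_0$. The Frobenius module of $W_\chi|_{G_L}$ is a sum of components indexed by the embeddings $\tau:L_0\hookrightarrow\Qpbar$. The component at $\tau$ is $\Lambda_a\otimes\Qpbar$, where $a$ is determined by $\lambda\chi(\zeta)=\tau(\zeta)^{-a}$ for $\zeta\in\mu_N$. Frobenius permutes the components cyclically, through the maps $\Phi:\Lambda_{a'}\to\Lambda_a$.

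As $\tau$ varies, $a$ runs through a coset $\mathcal A_\fP$ of $\langle p\rangle$ in $(\Z/N\Z)^\times$. The map $\fP\mapsto\mathcal A_\fP$ is a bijection from the primes of $K$ above $p$ to the set of these cosets.

\begin{proposition}\label{prop:crit}
Let $p$ be sufficiently large in terms of $N$, and let $\p$ be the prime of $F$ below $\fP$.
\begin{enumerate}
\item If $Y_{p,0}(r_p(a))\neq0$ for every $a\in\mathcal A_\fP$, then $\rho_{N,\lambda}$ is ordinary at $\p$.
\item If $Y_{p,0}(r_p(a))\,Y_{p,2}(r_p(a))\neq0$ for some $a\in\mathcal A_\fP$, then $\rho_{N,\lambda}$ is strongly indecomposable at $\p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $L=K_\fP$. By Lemma~\ref{lem:flat}, the reduction of $\Phi:\Lambda_{a'}\to\Lambda_a$ has kernel $\F_p\bar e_{r_p(a')}$ and image $\F_p\gamma_0$. By hypothesis, the image of each of these maps differs from the kernel of the next. So their composite around $\mathcal A_\fP$ has exactly one unit eigenvalue. The slope zero part is then a weakly admissible submodule of rank one with Hodge--Tate weights zero. It gives an unramified line in $W_\chi|_{G_L}$. This line is the space of inertia invariants, so it is stable under $G_\p$, because $K/F$ is unramified at $\p$.

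(2) Suppose that $\rho_{N,\lambda}$ is a sum of two characters on $G_L$ for some finite $L/K_\fP$. Each component $\Lambda_a\otimes\Qpbar$ is then a sum of two lines, and $\Phi$ respects these decompositions. The filtration respects them too, so in each component one of the two lines is spanned by $e_{s_a}$.

Consider a component with index $a'$. Write the other line as the span of a primitive vector $\alpha e_{s_{a'}}+\beta h_{a'}$, and put $\nu=v_p(\beta)$. Thus $\nu$ is the valuation of the determinant of primitive generators of the two lines. In the next component, the two lines are spanned by
\[
\tilde\gamma_2\qquad\text{and}\qquad p^2\alpha\tilde\gamma_2+\beta\tilde\gamma_0,
\]
where $\tilde\gamma_0=\Phi(h_{a'})$ and $\tilde\gamma_2=p^{-2}\Phi(e_{s_{a'}})$ form a basis of $\Lambda_a$. Hence $\nu$ is replaced by $\max(\nu-2,0)$. Since the components form a cycle, $\nu=0$ in all of them.

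It follows that in every component the two lines reduce to the spans of $\gamma_2$ and $\gamma_0$. One of them is spanned by $e_{s_a}$. So $\bar e_{r_p(a)}$ is proportional to $\gamma_0$ or to $\gamma_2$ for every $a\in\mathcal A_\fP$, contrary to the hypothesis.
\end{proof}

\section{Zeros of solutions modulo \texorpdfstring{$p$}{p}}\label{sec:zeros}

The main result of this section concerns arbitrary solutions modulo $p$. No compatibility between different primes is assumed. Constants implied by $\ll$ are absolute.

\begin{proposition}\label{prop:zeros}
Let $N$ be sufficiently large. For each large prime $p$, choose a solution $Y_p$ modulo $p$, and let
\[
z_p=\#\{a\in(\Z/N\Z)^\times:\ Y_p(r_p(a))=0\}.
\]
Then
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}\frac{z_p}{\varphi(N)}\ll N^{-1/5}(\log N)^2 .
\]
\end{proposition}

We first prove a height bound and a zero estimate. For $a\in(\Z/N\Z)^\times$, define rational numbers $y_j=y_j(a)$ by $y_0=0$, $y_1=1$ and
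\begin{equation}\label{eq:yj}
(s_a+j+1)^2y_{j+1}+P(s_a+j)\,y_j-(s_a+j)^2y_{j-1}=0\qquad(j\geq1).
\end{equation}
Write $(y_j:y_{j+1})=(v_{a,j}:w_{a,j})$ with coprime integers $v_{a,j},w_{a,j}$.

\begin{lemma}\label{lem:height}
If $m$ is sufficiently large in terms of $N$, then for all $a$ and all $j\leq m$,
\[
\log\max(|v_{a,j}|,|w_{a,j}|)\ll m(\log N)^2 .
\]
\end{lemma}

\begin{proof}
Write $s=s_a$. From \eqref{eq:yj} we have $|y_{j+1}|\leq11|y_j|+|y_{j-1}|$, so $|y_j|\leq12^j$.

To bound the denominators, put $\vartheta=t\,d/dt$ and $\Pi=1+11t-t^2$, and let $\mathcal M=\vartheta\,\Pi\,\vartheta+3t-t^2$. Then
\[
\mathcal M(t^n)=n^2t^n+P(n)t^{n+1}-(n+1)^2t^{n+2}.
\]
This operator kills $b=\sum_n(-1)^nb_nt^n\in1+t\Z[[t]]$, and hence $b\,\mathcal M(bh)=\vartheta(\Pi b^2\vartheta h)$ for every $h$. It follows that
\[
G=b\cdot\vartheta^{-1}\Bigl(\frac1{\Pi b^2}\,\vartheta^{-1}\bigl((s+1)^2t^{s+1}b\bigr)\Bigr)=t^{s+1}+\cdots
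\]
satisfies $\mathcal MG=(s+1)^2t^{s+1}$. Comparing coefficients gives $G=\sum_jy_jt^{s+j}$. The operator $\vartheta^{-1}$ multiplies $t^{s+i}$ by $N/(Ni-a)$. Therefore $\Delta^2y_j\in\Z$ for $j\leq m+1$, where
\[
\Delta=\operatorname{lcm}\{Ni-a:\ 1\leq i\leq m+1\}.
\]

Let $\ell$ be a prime factor of $\Delta$, and let $c$ be the least positive residue of $-a/\ell$ modulo $N$. Then $\ell\leq N(m+1)/c$. Higher prime powers contribute $o(m)$ to $\log\Delta$. For fixed $N$, the prime number theorem in arithmetic progressions gives
\[
\log\Delta\leq(1+o(1))\,\frac{Nm}{\varphi(N)}\sum_{c\leq N}\frac1c\ll m(\log N)^2 .\qedhere
\]
\end{proof}

The recurrence defines a birational map of $\mathbb A^1\times\mathbb P^1$, namely
\[
T\bigl(s,(v:w)\bigr)=\bigl(s+1,\ ((s+2)^2w:(s+1)^2v-P(s+1)w)\bigr).
\]
It is an isomorphism on the fibres above $s\notin\Z$, and it sends $(s_a+j,(v_{a,j}:w_{a,j}))$ to the point with index $j+1$. We call an irreducible curve \emph{horizontal} if it dominates $\mathbb A^1$.

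\begin{lemma}\label{lem:periodic}
No horizontal curve over $\C$ is periodic under $T$.
\end{lemma}

\begin{proof}
Suppose that $T^k\Gamma=\Gamma$ with $k\geq1$. The normalization of $\Gamma$ has finitely many branch points in $\mathbb A^1$, and they are stable under translation by $k$. So there are none, and $\Gamma$ is the graph $w/v=R(s)$ of a rational function.

As $s\to\infty$, the action of $T$ on the fibres tends to $z\mapsto1/z-11$. The only periodic points of this map are its fixed points $\kappa_\pm=(-11\pm5\sqrt5)/2$, and their multipliers $-\kappa_\pm^{-2}$ are not roots of unity. Thus $R(\infty)=\kappa$ is one of $\kappa_\pm$.

We claim that $\kappa$ determines $R$. Suppose that two $T^k$-invariant graphs with limit $\kappa$ differ by $cs^{-n}+O(s^{-n-1})$. Applying $T^k$ gives $c=(-\kappa^{-2})^kc$, so $c=0$. This proves the claim. Applied to $T\Gamma$, it shows that $T\Gamma=\Gamma$. Applied to the conjugates of $\Gamma$, it shows that $R\in\Q(\sqrt5)(s)$.

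By conjugation we now have invariant graphs $R_\pm\in\Q(\sqrt5)(s)$ with limits $\kappa_\pm$. Their products along the large integers give two solutions of \eqref{eq:rec}, one exponentially decaying and one exponentially growing. The bounded solution $I(n)$ is a multiple of the first. So $I(n+1)/I(n)=R_+(n)$ for large $n$, contradicting \eqref{eq:transc}.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $Q(s;v,w)$ be a nonzero polynomial of degree at most $d$ in $s$, homogeneous of degree $g\geq1$ in $(v,w)$. Suppose that there are $k$ values of $a$ for which
\[
Q(s_a+j;v_{a,j},w_{a,j})=0\qquad(1\leq j\leq m).
\]
Then $k(m-g)\leq 2g(d+g^2)$.
\end{lemma}

\begin{proof}
For $0\leq i\leq g$, put $Q_i=Q\circ T^i$, using the polynomial formula for $T$. It is homogeneous of degree $g$ in $(v,w)$, and has degree at most $d+2g^2$ in $s$.

The $Q_i$ have no common factor in $\C(s)[v,w]$. Otherwise there would be a horizontal curve $\Gamma$ such that $\Gamma,T\Gamma,\dots,T^g\Gamma$ all lie in $\{Q=0\}$. This set has at most $g$ horizontal components, so $\Gamma$ would be periodic, contrary to Lemma~\ref{lem:periodic}.

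Hence some linear combination of the $Q_i$ is coprime to $Q$ in $\C(s)[v,w]$. Its resultant with $Q$ is a nonzero polynomial in $s$ of degree at most $2g(d+g^2)$. This resultant vanishes at $s_a+j$ for each of the $k$ values of $a$ and each $1\leq j\leq m-g$. These points are distinct.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zeros}]
Fix $N$, let $X$ be sufficiently large in terms of $N$, and set
\[
d=\lfloor XN^{-1/5}\rfloor,\qquad g=\lceil N^{2/5}\rceil,\qquad m=\lfloor XN^{-3/5}\rfloor,\qquad \eta=N^{-1/5}(\log N)^2 .
\]

\emph{The auxiliary polynomial.} We look for
\[
Q(s;v,w)=\sum_{i=0}^{d-1}\sum_{l=0}^{g}c_{il}\binom{Ns}{i}v^lw^{g-l},\qquad c_{il}\in\Z .
\]
Such a polynomial has $p$-integral coefficients for $p>X$. We require that
\begin{equation}\label{eq:aux}
Q\bigl(n;Y_p(n),Y_p(n+1)\bigr)=0\ \text{ in }\F_p\qquad(X<p\leq2X,\ \ 0\leq n\leq p-2).
\end{equation}
These conditions define a sublattice of $\Z^{d(g+1)}$ of index at most $\prod_{X<p\leq2X}p^p\leq e^{2X^2}$. By Minkowski's theorem, there is a nonzero solution with $|c_{il}|\leq\exp(2X^2/dg)$.

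For $1\leq j\leq m$, put $q_{a,j}=Q(s_a+j;v_{a,j},w_{a,j})$. Since $N(s_a+j)$ is an integer between $0$ and $NX$, the number $q_{a,j}$ is an integer. By Lemma~\ref{lem:height}, if it is nonzero then
\begin{equation}\label{eq:size}
\log|q_{a,j}|\leq\log\bigl(d(g+1)\bigr)+\frac{2X^2}{dg}+d\log\frac{eNX}{d}+O\bigl(gm(\log N)^2\bigr)\leq C\eta X,
\end{equation}
with $C$ an absolute constant.

\emph{Divisibility.} Let $X<p\leq2X$, and write $r=r_p(a)$. Suppose that
\begin{equation}\label{eq:good}
Y_p(r)=0\qquad\text{and}\qquad r+m\leq p-2 .
\end{equation}
We have $s_a\equiv r\pmod p$, so the leading coefficient in \eqref{eq:yj} is a $p$-adic unit for $1\leq j\leq m$. By induction, $y_j$ is $p$-integral and
\[
Y_p(r+j)\equiv Y_p(r+1)\,y_j\pmod p\qquad(0\leq j\leq m+1).
\]
Since $Y_p$ has no two consecutive zeros, $(v_{a,j},w_{a,j})$ reduces to a multiple of the pair $(Y_p(r+j),Y_p(r+j+1))$. By \eqref{eq:aux}, we conclude that $p\mid q_{a,j}$ for $1\leq j\leq m$.

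The second condition in \eqref{eq:good} excludes few primes. By \eqref{eq:r}, if it fails then
\[
N-a'<N(m+2)/p\leq2N^{2/5},\qquad\text{where } pa'\equiv a\pmod N .
\]
For given $a$, this confines $p$ to at most $2N^{2/5}$ classes modulo $N$. The sum of $\log p$ over these primes is at most $3XN^{2/5}/\varphi(N)\leq\eta X$.

\emph{Conclusion.} Put
\[
\delta_a=\frac1X\sum_{\substack{X<p\leq2X\\ Y_p(r_p(a))=0}}\log p\ \leq\ 2 .
\]
If $\delta_a>(C+1)\eta$, then each $q_{a,j}$ is divisible by an integer greater than $e^{C\eta X}$. By \eqref{eq:size}, we get $q_{a,j}=0$ for $1\leq j\leq m$. By Lemma~\ref{lem:zero}, the number of such $a$ is at most
\[
\frac{2g(d+g^2)}{m-g}\leq3N^{4/5}.
\]
Therefore
\[
\frac1X\sum_{X<p\leq2X}z_p\log p=\sum_a\delta_a\leq(C+1)\eta\,\varphi(N)+6N^{4/5}\ll\eta\,\varphi(N).
\]
This holds for every large $X$, and summing over dyadic intervals completes the proof.
\end{proof}

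\section{Indecomposability}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:N}}
For large $p$, let
\[
\mathcal Z_p=\{a\in(\Z/N\Z)^\times:\ Y_{p,0}(r_p(a))\,Y_{p,2}(r_p(a))=0\}.
\]
Let $\mathcal P_N$ be the set of primes to which Proposition~\ref{prop:crit} applies and for which $\#\mathcal Z_p\leq N^{-1/11}\varphi(N)$. Apply Proposition~\ref{prop:zeros} to $Y_{p,0}$ and to $Y_{p,2}$. It shows that the complement of $\mathcal P_N$ has upper density $\ll N^{1/11-1/5}(\log N)^2$. This is at most $N^{-1/11}$ for large $N$.

Fix $p\in\mathcal P_N$ and $\lambda$. The cosets $\mathcal A_\fP$ partition $(\Z/N\Z)^\times$ into sets of size $o_N(p)$. The proportion of them contained in $\mathcal Z_p$ is at most $N^{-1/11}$. The proportion that meet $\mathcal Z_p$ is at most $o_N(p)N^{-1/11}$. All primes of $F$ above $p$ have the same number of primes of $K$ above them. Both assertions now follow from Proposition~\ref{prop:crit}. \qed

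\subsection{Proofs of Theorems \ref{thm:all} and \ref{thm:ord}}
Let $N$ be large and odd, and take $f=f_N$ from Proposition~\ref{prop:aut}. Its Hecke field lies in $E$, so each of its $p$-adic representations is the restriction of some $\rho_{N,\lambda}$. Being ordinary and being strongly indecomposable are both preserved under restriction to an open subgroup. If $f$ had CM, then $\rho_{N,\lambda}$ would be a sum of two characters on an open subgroup of $G_F$. It would then be strongly indecomposable at no prime, contrary to Theorem~\ref{thm:N}. Thus $f$ is non-CM.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $N$ to be a large prime. In the cyclic group $(\Z/N\Z)^\times$, the proportion of elements that generate a subgroup of index at least $N^{1/11}$ is at most
\[
\sum_{\substack{k\mid N-1\\ k\geq N^{1/11}}}\frac1k\leq N^{-1/11+o(1)}.
\]
Remove the primes in these classes from $\mathcal P_N$, and call the remaining set $\mathcal P$. Its lower density is at least $1-\varepsilon$ when $N$ is large. For $p\in\mathcal P$, the field $F$ has fewer than $N^{1/11}$ primes above $p$. By Theorem~\ref{thm:N}(1), the number of them at which $\rho_{N,\lambda}$ is not strongly indecomposable is less than $1$.
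\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ord}]
By \cite[Theorem 1]{EPS}, there is a constant $c$ such that the exponent of $(\Z/n\Z)^\times$ is less than $(\log n)^{c\log\log\log n}$ for infinitely many $n$. The largest power of $2$ dividing $n$ is at most four times this exponent. Passing to odd parts, we find arbitrarily large odd $N$ such that $o_N(p)\leq N^{1/22}$ for all $p\nmid N$. Choose such an $N$ with $N^{-1/11}\leq\varepsilon$, and take $\mathcal P=\mathcal P_N$. The proportion in Theorem~\ref{thm:N}(2) is at least $1-N^{-1/22}$, which is positive.
\end{proof}

\section{Future problems}\label{sec:future}

The proof of Proposition~\ref{prop:zeros} needs many exponents $s_a$, and this is why $N$ is large. Some restriction on $N$ is unavoidable, since the surface $Z_2$ belongs to the CM form $\eta(4\tau)^6$ \cite{SB}. We close with three questions that our argument leaves open.
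\begin{itemize}
\item Can the method reach $N=3$? In that case the cohomology of $Z_N$ is described by elliptic newforms of weight $3$ \cite{LLY}.
\item Is $\rho_{N,\lambda}$ indecomposable at infinitely many primes of degree one? The primes $p\equiv\pm1\pmod N$ are too sparse for Proposition~\ref{prop:zeros} to apply to them.
\item Does Ap\'ery's recurrence for $\zeta(3)$ give analogous results in weight $4$?
\end{itemize}

\appendix
\section{Notation}\label{sec:notation}
\begin{itemize}
\item $S$, $D=D_0+D_\infty$, $t$, $\omega$: the surface $\overline M_{0,5}$, its boundary, and the function and form in \eqref{eq:div}.
\item $K$, $F=F_N$, $E$: the fields $\Q(\zeta_N)$, $\Q(\zeta_N+\zeta_N^{-1})$ and $\Q(\zeta_{4N})$.
\item $\varphi(N)$, $o_N(p)$: Euler's function, and the order of $p$ modulo $N$.
\item $s_a=-a/N$, and $r_p(a)$: its least nonnegative residue modulo $p$.
\item $\cL(s,B)$, $H(s)$, $e_s$: the connection $t^s\cO(B)$, its cohomology on $U$, and the class of $t^s\omega$.
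\item $\Lambda_a$, $\Phi$: the de Rham lattice for $s_a$, and the crystalline Frobenius.
\item $Y_{p,0}$, $Y_{p,2}$: the two solutions modulo $p$ in Lemma~\ref{lem:flat}.
\item $\mathcal A_\fP$: the coset of $\langle p\rangle$ in $(\Z/N\Z)^\times$ attached to $\fP$ and $\lambda$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Ap} R. Ap\'ery, \emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque \textbf{61} (1979), 11--13.

\bibitem{ALL} A. O. L. Atkin, W.-C. W. Li and L. Long, \emph{On Atkin and Swinnerton-Dyer congruence relations (2)}, Math. Ann. \textbf{340} (2008), 335--358.

\bibitem{Bach} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, arXiv:2612.09531.

\bibitem{BGV} B. Balasubramanyam, E. Ghate and V. Vatsal, \emph{On local Galois representations associated to ordinary Hilbert modular forms}, Manuscripta Math. \textbf{142} (2013), 513--524.

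\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014), 501--609.

\bibitem{Be} F. Beukers, \emph{A note on the irrationality of $\zeta(2)$ and $\zeta(3)$}, Bull. London Math. Soc. \textbf{11} (1979), 268--272.

\bibitem{CWE} F. Castella and C. Wang-Erickson, with an appendix by H. Hida, \emph{Class groups and local indecomposability for non-CM forms}, J. Eur. Math. Soc. \textbf{24} (2022), 1103--1160.

\bibitem{Col} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996), 215--241.

\bibitem{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

\bibitem{EPS} P. Erd\H os, C. Pomerance and E. Schmutz, \emph{Carmichael's lambda function}, Acta Arith. \textbf{58} (1991), 363--385.

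\bibitem{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{Fal} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25--80.

\bibitem{GV} E. Ghate and V. Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier \textbf{54} (2004), 2143--2162.

\bibitem{Gross} B. H. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. \textbf{61} (1990), 445--517.

\bibitem{Hida} H. Hida, \emph{Local indecomposability of Tate modules of non-CM abelian varieties with real multiplication}, J. Amer. Math. Soc. \textbf{26} (2013), 853--877.

\bibitem{HK} O. Hyodo and K. Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque \textbf{223} (1994), 221--268.

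\bibitem{Kato} K. Kato, \emph{On $p$-adic vanishing cycles (application of ideas of Fontaine--Messing)}, Adv. Stud. Pure Math. \textbf{10} (1987), 207--251.

\bibitem{LLL} W.-C. W. Li, T. Liu and L. Long, \emph{Potentially $\mathrm{GL}_2$-type Galois representations associated to noncongruence modular forms}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5341--5377.

\bibitem{LLY} W.-C. W. Li, L. Long and Z. Yang, \emph{On Atkin--Swinnerton-Dyer congruence relations}, J. Number Theory \textbf{113} (2005), 117--148.

\bibitem{PZ} A. Perelli and U. Zannier, \emph{On recurrent mod $p$ sequences}, J. Reine Angew. Math. \textbf{348} (1984), 135--146.

\bibitem{SB} J. Stienstra and F. Beukers, \emph{On the Picard--Fuchs equation and the formal Brauer group of certain elliptic $K3$-surfaces}, Math. Ann. \textbf{271} (1985), 269--304.

\bibitem{Yam} G. Yamashita, \emph{$p$-adic Hodge theory for open varieties}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011), 1127--1130.

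\bibitem{Zhao} B. Zhao, \emph{Local indecomposability of Hilbert modular Galois representations}, Ann. Inst. Fourier \textbf{64} (2014), 1521--1560.

\bibitem{Delta} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, arXiv:2612.16169.

\end{thebibliography}
\end{document}
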